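\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rems*}{Remarks}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Spectrum and expansion of thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The congruence covers of a thin group have a uniform spectral gap, but a gap
of reasonable size has been available only when the critical exponent is close
to its maximum. We obtain an explicit gap as soon as the critical exponent
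exceeds the best bound towards Selberg's conjecture. This covers the Apollonian
group and the graphs of Lubotzky's 1-2-3 problem. The proof rests on a large
sieve inequality for matrix coefficients, which applies to Ramanujan complexes
as well.
\end{abstract}

\maketitle

\section{Introduction}

Write the Laplace eigenvalues of a hyperbolic $(D+1)$-manifold as $s(D-s)$.
For the principal congruence subgroups $\Gamma(n)$ of $\Gamma=SL_2(\Z)$, Selberg
proved that the nonzero eigenvalues below $\frac14$ have $s\le\frac34$, and
conjectured that there are none \cite{Se}. The bound of Kim and Sarnak
\cite{KS} is $s\le\frac{39}{64}$.

A Zariski dense subgroup $\Lambda\le\Gamma$ of infinite index is called
\emph{thin}. Its size is measured by its critical exponent $\delta$. When
$\Lambda$ is finitely generated and $\delta>\frac12$, the spectrum of
$\Lambda\bs\HH^2$ begins at $\delta(1-\delta)$. By \cite{BG,BGS,BV}, the covers
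given by $\Lambda(n)=\Lambda\cap\Gamma(n)$ have a uniform gap above this
eigenvalue. The gap is the input of the affine sieve, and its size determines
the strength of the output.

These proofs go through product theorems, and the resulting constants are
minute. The gaps of reasonable size that we know of all come from the
multiplicity method of Sarnak and Xue \cite{SX}, which needs $\delta$ close to
$D$. Gamburd \cite{Ga} showed that new eigenvalues at large prime level have
$s\le\frac56$. For Schottky groups with $\delta>\frac45$, Calder\'on and Magee
\cite{CM} improved this to $\frac\delta6+\frac23$. Magee \cite{Ma} treated
higher dimensions, with the threshold $\frac{11}6$ for $\HH^3$.

The two standard examples of thin groups lie outside these ranges. The first is
the group of Lubotzky's 1-2-3 problem \cite{Lu}, generated by
\begin{equation}\label{eq:ab}
a=\begin{pmatrix}1&3\\0&1\end{pmatrix},\qquad
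b=\begin{pmatrix}1&0\\3&1\end{pmatrix},
\end{equation}
for which $\delta\approx0.752$. Kowalski \cite{Ko2} made \cite{BG} explicit for
this group, and obtained a gap of the shape $2^{-2^c}$ with $c>30$. The second
is the Apollonian group, for which $D=2$ and $\delta\approx1.306$. Varj\'u
\cite[Appendix]{BK} proved a uniform gap for it, without a numerical value.

In this paper we solve the problem of finding a numerical Selberg theorem for
these groups, and improve the three explicit bounds above. In short, the new
spectrum stays below the midpoint between $\delta$ and the Selberg exponent of
the ambient lattice. We state the result here for $SL_2$, and in every
dimension in Theorem~\ref{thm:main}.

\begin{thm}\label{thm:intro}
Let $\Lambda$ be a geometrically finite subgroup of $SL_2(\OO)$, with critical
exponent $\delta>\tau$, where either
\begin{align*}
&\OO=\Z, && D=1, && \tau=\tfrac{39}{64},\quad\text{or}\\
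&\OO\text{ is the ring of integers of an imaginary quadratic field}, && D=2,
&& \tau=\tfrac{39}{32}.
\end{align*}
For every $s>\frac{\delta+\tau}2$ there is an $n_0$ such that, for all $n\ge1$,
the spaces $\Lambda(n)\bs\HH^{D+1}$ and $\Lambda(\gcd(n,n_0))\bs\HH^{D+1}$ have
the same spectrum below $s(D-s)$, with the same multiplicities.
\end{thm}

For $\OO=\Z$ the threshold on $\delta$ drops from $\frac45$ to $\frac{39}{64}$,
and the bound $\frac\delta2+\frac{39}{128}$ is smaller than
$\frac\delta6+\frac23$ for every $\delta\le1$.

Our argument has a parallel in the work of Golubev and Parzanchevski on Ramanujan
complexes \cite{GP}. They identify forms with fixed vectors in
$L^2(\Gamma\bs G)$ and realize the simplicial operators as Hecke operators. They
then express a combinatorial count as a matrix entry of such an operator, whose
trivial and nontrivial parts can be estimated separately. An operator attached
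to a thin group is not a Hecke operator of $\Gamma$, so this does not apply
directly. We use Hecke operators on forms with values in $\End(V)$, for a
representation $V$ of $\Gamma/\Gamma(n)$. The matrix entry is then a sum of
squares, and a sum of squares can be restricted to any subset of $\Gamma$. For
the modular group the outcome is the following.

\begin{thm}\label{thm:intro-sieve}
There is an absolute constant $C$ such that for every irreducible unitary
representation $\rho$ of $SL_2(\Z/n\Z)$, all unit vectors $v,w$ and all
$T\ge2$,
\[
\sum_{\gamma\in SL_2(\Z),\ \|\gamma\|\le T}|\langle\rho(\gamma)v,w\rangle|^2
\le C\left(\frac{T^2}{\dim\rho}+T^{39/32}\log T\right).
\]
\end{thm}

Section \ref{sec:comb} turns to combinatorial consequences. It uses only
\S\ref{sec:sieve}, and can be read without the rest of Section
\ref{sec:spec}. Together with Theorem~\ref{thm:intro} it gives the following.

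\begin{thm}\label{thm:apps}
\begin{enumerate}
\item \textsc{(The 1-2-3 graphs)} There is a $p_0$ such that, if $n$ has no
prime factor below $p_0$, then all nontrivial adjacency eigenvalues of the
$4$-regular Cayley graph of $SL_2(\Z/n\Z)$ with respect to
$a^{\pm1},b^{\pm1}$ are at most $3.99$.
\item \textsc{(The Apollonian group)} Let $\Lambda\le SL_2(\Z[i])$ be the spin
form of the Apollonian group, whose lowest eigenvalue is $0.9065\ldots$. There
is an $n_0$ such that, for all $n$, every eigenvalue of $\Lambda(n)\bs\HH^3$
below $0.931$ comes from level $\gcd(n,n_0)$.
\item \textsc{(Ramanujan complexes)} In a non-partite Ramanujan Cayley complex
of type $\widetilde A_{d-1}$ over $\mathbb F_q$, forbid any fixed set of
transitions of the geodesic edge flow, and let $\alpha$ be the growth rate of
what remains. The new eigenvalues of the restricted flow have modulus at most
$\sqrt{\alpha q^{(d-1)/2}}+o(1)$, as the degrees of the nontrivial
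irreducible representations of the underlying group tend to infinity.
\end{enumerate}
\end{thm}

Part (1) shows in particular that the 1-2-3 problem, first solved in \cite{BG},
can be solved from \cite{KS} with no additive combinatorics.

Several ingredients are borrowed. Enlarging a nonnegative sum from $\Lambda$ to
$\Gamma$ is Gamburd's device \cite{Ga}, and the use of large dimension goes back
to \cite{SX}. In those works the sum is a trace. Here it involves a single
matrix coefficient, and the spectral gap of $\Gamma$ replaces lattice point
counting. Applying a spectral gap to $\rho\otimes\overline\rho$ is classical in
the theory of property (T) \cite{Wa}, and underlies the large sieve of
\cite{Ko1}. Shalom \cite{Sh1,Sh2} transferred expansion from a lattice to
certain subgroups of infinite index, by means of invariant means.

One expects that there are no new eigenvalues below $D^2/4$ once the level
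avoids a finite set of primes. We do not prove this. Our method says nothing
when $\delta\le\tau$, and we do not compute $n_0$ or $p_0$.

\section{Lattices and Hecke operators}

We collect the notation and the known results that will be used.

\subsection{Twisted forms}

Let $G$ be a unimodular, second countable, locally compact group, $\Lambda\le G$
a discrete subgroup, and $(\rho,V)$ a finite-dimensional unitary representation
of $\Lambda$. We write $L^2(\Lambda\bs G;\rho)$ for the space of $f:G\to V$ with
$f(\gamma g)=\rho(\gamma)f(g)$ for $\gamma\in\Lambda$ and
$|f|\in L^2(\Lambda\bs G)$. Every $\eta\in L^1(G)$ defines a \emph{Hecke
operator}
\[
(T_\eta f)(g)=\int_Gf(gh)\eta(h)\,dh,\qquad\|T_\eta\|\le\|\eta\|_1 .
\]
For $G=PGL_3$ over a nonarchimedean local field and trivial $\rho$, it is shown
in \cite[\S3.1]{GP} that the $i$-forms are the vectors fixed by the stabilizer
of an $i$-cell, and that the boundary maps are of the form $T_\eta$. Here we
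let $\rho$ vary.

A compactly supported $u\in L^2(G;V)$ has the periodization
$(P_\Lambda u)(g)=\sum_{\gamma\in\Lambda}\rho(\gamma)^{-1}u(\gamma g)$, which
lies in $L^2(\Lambda\bs G;\rho)$. Unfolding gives
\begin{equation}\label{eq:unfold}
\langle T_\eta P_\Lambda u,P_\Lambda u'\rangle
=\sum_{\gamma\in\Lambda}\int_G\int_G\eta(x^{-1}\gamma y)\,
\langle\rho(\gamma)u(y),u'(x)\rangle\,dx\,dy .
\end{equation}
If $\Lambda'$ is a normal subgroup of finite index in $\Lambda$, then as
representations of $G$
\begin{equation}\label{eq:decomp}
L^2(\Lambda'\bs G)\cong\bigoplus_{\rho\in\mathrm{Irr}(\Lambda/\Lambda')}
L^2(\Lambda\bs G;\rho)^{\oplus\dim\rho}.
\end{equation}
For a lattice $N$, we denote by $L^2_0(N\bs G)$ the orthogonal complement of the
constants.

\subsection{Hyperbolic space}\label{sec:hyp}

Let $G$ be $SL_2(\mathbb R)$, $SL_2(\mathbb C)$ or $SO_0(D+1,1)$, acting on
$\HH=\HH^{D+1}=G/K$ with base point $o=K$. We normalize the Haar measure to
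project to the Riemannian volume, and put
\[
|g|=\dist(o,go),\qquad B_R=\{g:|g|\le R\},\qquad\lambda(s)=s(D-s).
\]
The function $\lambda$ is decreasing on $[\frac D2,\infty)$. In
$SL_2(\mathbb R)$ one has $e^{|g|}=\|g\|^2$, for the operator norm.

We have $\vol(B_R)\le Ce^{DR}$, so that a discrete group $\Lambda$ satisfies
$|\Lambda\cap B_R|\le Ce^{DR}$. Its \emph{critical exponent} $\delta$ is the
infimum of the $s$ for which $|\Lambda\cap B_R|=O(e^{sR})$. The $K$-fixed vectors
in $L^2(\Lambda\bs G;\rho)$ are the equivariant functions $\HH\to V$, and we
write $\lambda_0(\Lambda;\rho)$ for the bottom of the spectrum of the Laplacian
$\Delta\geq0$ on them ($+\infty$ if there are none).

\begin{defn}
A lattice $N\le G$ \emph{has exponent} $\tau\in[\frac D2,D)$ if the spectrum of
$\Delta$ on $L_0^2(N\bs G)^K$ is contained in $[\lambda(\tau),\infty)$.
\end{defn}

We need three analytic facts.

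\emph{Ball averages.} The operator $T_{\one_{B_R}}$ factors through the $K$-fixed
vectors. There it is a function of $\Delta$, whose value at $\lambda(s)$ is
$\int_{B_R}\varphi_s$, with $\varphi_s$ the spherical function. For
$\frac D2\le\Re s\le\tau$ one has
$|\varphi_s(g)|\le\varphi_\tau(g)\le C(1+|g|)e^{-(D-\tau)|g|}$. Hence, if $N$ has
exponent $\tau$,
\begin{equation}\label{eq:ball}
\big\|T_{\one_{B_R}}\big|_{L^2_0(N\bs G)}\big\|\le C(1+R)e^{\tau R},
\end{equation}
with $C$ independent of $N$ and $R$.

\emph{The heat kernel.} On $K$-fixed vectors $e^{-t\Delta}=T_{p_t}$. By
\cite[Thm.\ 3.1]{DM}, with $r=|g|$,
\[
0<p_t(g)\le C\,t^{-\frac{D+1}2}(1+r+t)^{\frac{D-2}2}(1+r)\,
e^{-\frac{D^2t}4-\frac{Dr}2-\frac{r^2}{4t}} .
\]
Since $\frac{r^2}{4t}\ge\kappa r-\kappa^2t$ for every $\kappa$, taking
$\kappa=s-\frac D2$ gives
\begin{equation}\label{eq:heat}
p_t(g)\le C(1+|g|)^{D}e^{-\lambda(s)t-s|g|}\qquad(t\ge1,\ s\ge\tfrac D2).
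\end{equation}

\emph{The discrete spectrum.} We call $\Lambda$ \emph{geometrically finite} if it
has a fundamental polyhedron with finitely many sides. For $D=1$ this is the
same as being finitely generated. By Lax and Phillips \cite{LP}, the spectrum of
$\Lambda\bs\HH$ below $\frac{D^2}4$ then consists of finitely many eigenvalues
of finite multiplicity.

\subsection{Congruence subgroups}

Let $\Gamma=SL_2(\OO)$, $D$ and $\tau$ be as in Theorem~\ref{thm:intro}. The
only deep input of this paper for hyperbolic space is the bound $\frac7{64}$
towards the Ramanujan conjecture for $GL_2$, in the following form.

\begin{thm*}[\cite{KS} for $D=1$, \cite{BB} for $D=2$]
Every $\Gamma(n)$ has exponent $\tau$.
\end{thm*}

The next lemma is a standard consequence of strong approximation.

\begin{lem}\label{lem:small}
Let $\Lambda\le\Gamma$ be finitely generated with $\delta>\frac D2$, and let
$m_0\ge1$. There is an $n_0$ such that, for all $n$, every irreducible
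representation of $\Lambda/\Lambda(n)$ of dimension less than $m_0$ is trivial
on $\Lambda(\gcd(n,n_0))$.
\end{lem}

\begin{proof}
The identity component of a proper real algebraic subgroup of $G$ is solvable,
compact or (for $D=2$) conjugate to $SL_2(\mathbb R)$, so its discrete subgroups
have $\delta\le\frac D2$. Thus $\Lambda$ is Zariski dense in $G$ as a real
group. By strong approximation \cite{We,No}, its closure $L$ in
$\widehat\Gamma=SL_2(\widehat\OO)$ is open.

By Jordan's theorem, a continuous representation of $L$ of dimension less than
$m_0$ is trivial on $[U,U]$, for some open $U\le L$ whose index is bounded in
terms of $m_0$. There are finitely many such $U$, as $L$ is topologically
finitely generated. Each closure $\overline{[U,U]}$ is open, because
$\mathfrak{sl}_2$ is perfect and almost all local factors of $\widehat\Gamma$ are
perfect. Choose $n_0$ so that $\widehat\Gamma(n_0)$ lies in all of these
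closures.

A representation as in the statement is a representation of $L$ which is trivial
on $L\cap\widehat\Gamma(n)$ and on $\widehat\Gamma(n_0)$. As
$\widehat\Gamma(n_0)\le L$, the product of these two groups is
$L\cap\widehat\Gamma(n)\widehat\Gamma(n_0)=L\cap\widehat\Gamma(\gcd(n,n_0))$.
\end{proof}

\section{Bounding the new spectrum}\label{sec:spec}

\subsection{Squares of matrix coefficients as Hecke operators}\label{sec:sieve}

In the following proposition $G$ is any unimodular, second countable, locally
compact group. It may be discrete.

\begin{prop}\label{prop:sieve}
Let $N\le\Gamma'$ be lattices in $G$ with $N$ normal in $\Gamma'$, and let
$(\rho,V)$ be an irreducible unitary representation of $\Gamma'/N$ of dimension
$m$. Let $\eta\in L^1(G)$ and $\psi\in L^2(G)$ be nonnegative, with $\psi$
compactly supported. Put
\[
\mu=\big\|T_\eta\big|_{L_0^2(N\bs G)}\big\|,\qquad
c(\gamma)=\int_G\int_G\eta(x^{-1}\gamma y)\psi(x)\psi(y)\,dx\,dy .
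\]
Then for all unit vectors $v,w\in V$
\[
\sum_{\gamma\in\Gamma'}c(\gamma)\,|\langle\rho(\gamma)v,w\rangle|^2
\le\Big(\frac{\|\eta\|_1}m+\mu\Big)\,\|P_{\Gamma'}\psi\|^2_{L^2(\Gamma'\bs G)} .
\]
\end{prop}

\begin{proof}
Let $\sigma$ be the action of $\Gamma'$ by conjugation on $\End(V)$, with the
Hilbert--Schmidt inner product, and let $E_v$ be the orthogonal projection on
$\mathbb Cv$. Then
$\langle\sigma(\gamma)E_v,E_w\rangle=|\langle\rho(\gamma)v,w\rangle|^2$. By
\eqref{eq:unfold}, the sum to be bounded equals
\begin{equation}\label{eq:entry}
\langle T_\eta P_{\Gamma'}(\psi E_v),P_{\Gamma'}(\psi E_w)\rangle ,
\end{equation}
computed in $L^2(\Gamma'\bs G;\sigma)$.

Decompose $\End(V)$ into the scalars and the traceless matrices, and let
$\sigma_0$ be the action on the latter. This splits
$L^2(\Gamma'\bs G;\sigma)$ into two orthogonal $T_\eta$-invariant subspaces. We
have $E_v=\frac1mI+E_v^0$ with $\|\frac1mI\|^2=\frac1m$ and $\|E^0_v\|\le1$, and
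likewise for $w$. The scalar parts contribute
\[
\tfrac1m\langle T_\eta P_{\Gamma'}\psi,P_{\Gamma'}\psi\rangle
\le\tfrac1m\|\eta\|_1\|P_{\Gamma'}\psi\|^2
\]
to \eqref{eq:entry}.

By Schur's lemma $\sigma_0$ has no invariant vectors, so
$\sum_{\gamma\in\Gamma'/N}\sigma_0(\gamma)=0$. Every coordinate of an element of
$L^2(\Gamma'\bs G;\sigma_0)$ therefore has integral zero on $N\bs G$. Thus
$T_\eta$ has norm at most $\mu$ on this space. Since
$|P_{\Gamma'}(\psi E_v^0)|\le P_{\Gamma'}\psi$ pointwise, the traceless parts
contribute at most $\mu\|P_{\Gamma'}\psi\|^2$.
\end{proof}

For the rest of this section $G$ is as in \S\ref{sec:hyp}.

\begin{cor}\label{cor:sieve}
Let $\Gamma\le G$ be a lattice and $\tau\in[\frac D2,D)$. There is a constant
$C=C(\Gamma,\tau)$ with the following property. If $N\le\Gamma'\le\Gamma$, where
$N$ is a lattice of exponent $\tau$ which is normal in $\Gamma'$, and $\rho$ is
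an irreducible unitary representation of $\Gamma'/N$, then for all unit vectors
$v,w$ and all $R\ge0$
\[
\sum_{\gamma\in\Gamma'\cap B_R}|\langle\rho(\gamma)v,w\rangle|^2
\le C\Big(\frac{e^{DR}}{\dim\rho}+(1+R)e^{\tau R}\Big).
\]
\end{cor}

\begin{proof}
Take $\psi=\one_{B_1}$ and $\eta=\one_{B_{R+2}}$. Then $c(\gamma)\ge0$ for all
$\gamma$, and $c(\gamma)=\vol(B_1)^2$ for $\gamma\in B_R$. Also
\[
\|P_{\Gamma'}\psi\|^2=\sum_{\gamma\in\Gamma'}\int_G\psi(\gamma x)\psi(x)\,dx
\le|\Gamma\cap B_2|\vol(B_1).
\]
The claim follows from Proposition~\ref{prop:sieve} and \eqref{eq:ball}.
\end{proof}

Theorem~\ref{thm:intro-sieve} is the case $\Gamma'=\Gamma=SL_2(\Z)$,
$N=\Gamma(n)$ and $e^R=T^2$.

\subsection{Passing to a subgroup}

\begin{thm}\label{thm:main}
Let $\Gamma\le G$ be a lattice, and $\Lambda\le\Gamma$ a geometrically finite
subgroup with critical exponent $\delta>\tau\ge\frac D2$. For every
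$s>\frac{\delta+\tau}2$ there is an $m_0$ with the following property. If $N$ is
a normal subgroup of finite index in $\Gamma$ which has exponent $\tau$, and
$\rho$ is an irreducible unitary representation of $\Lambda/(\Lambda\cap N)$
with $\dim\rho\ge m_0$, then
\[
\lambda_0(\Lambda;\rho)\ge s(D-s).
\]
\end{thm}

We first show that low spectrum is detected on a compact set which does not
depend on $\rho$. This is the usual localization argument for Schr\"odinger
operators. Write $Q(f)=\int|\nabla f|^2$, the integral being over
$\Lambda\bs G$.

\begin{lem}\label{lem:loc}
Let $\Lambda$ be geometrically finite and $\theta_0<\theta<\frac{D^2}4$. There
is an $r$ with the following property. For every $\rho$ with
$\lambda_0(\Lambda;\rho)<\theta_0$ there is a $K$-fixed unit vector
$f\in L^2(\Lambda\bs G;\rho)$, supported in $\Lambda B_r$, with $Q(f)<\theta$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_k$ be an orthonormal basis for the eigenfunctions on
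$\Lambda\bs\HH$ with eigenvalue below $\frac{D^2}4$. Choose a nonempty compact
$\Omega\subseteq\Lambda\bs\HH$ so large that
$\epsilon=\sum_i\int_{\Omega^c}|e_i|^2$ satisfies
$\frac{D^2}4(1-\epsilon)\ge\theta$. If a scalar function $h$ vanishes on
$\Omega$, its projection to the span of the $e_i$ has squared norm at most
$\epsilon\|h\|^2$, so that $Q(h)\ge\theta\|h\|^2$. The same inequality holds for
$\rho$-equivariant $h$ vanishing over $\Omega$, since
$|\nabla|h||\le|\nabla h|$.

Put $\beta(x)=\min\big(\frac\pi2,\sqrt{\theta-\theta_0}\,\dist(x,\Omega)\big)$.
Take an equivariant $h$ with $Q(h)<\theta_0\|h\|^2$, and let $h_1=h\cos\beta$
and $h_2=h\sin\beta$. Then
\[
Q(h_1)+Q(h_2)=Q(h)+\int|\nabla\beta|^2|h|^2<\theta\|h\|^2
=\theta\|h_1\|^2+\theta\|h_2\|^2 .
\]
As $h_2$ vanishes over $\Omega$, we have $Q(h_2)\ge\theta\|h_2\|^2$, and hence
$Q(h_1)<\theta\|h_1\|^2$. The support of $\cos\beta$ is compact and independent
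of $\rho$, so we can take $f=h_1/\|h_1\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s_1$, $s_2$ and $\theta$ with
\[
\tfrac{\delta+\tau}2<s_1<s_2<s,\qquad\lambda(s)<\theta<\lambda(s_2),
\]
and let $r$ be given by Lemma~\ref{lem:loc} for $\theta_0=\lambda(s)$. Below,
the constants $C,C_1,C_2$ depend on $\Gamma,\Lambda,\tau,s_1,s_2,r$, but not on
$N$, $\rho$, or the parameters $t\geq1$ and $J\in\mathbb N$. Assume that
$\dim\rho\ge e^{DJ}$ and $\lambda_0(\Lambda;\rho)<\lambda(s)$. We shall reach a
contradiction for a suitable choice of $t$ and $J$.

Let $A_j=\{\gamma\in\Lambda:j-1<|\gamma|\le j\}$ for $j\ge0$. The group
$\Gamma'=\Lambda N$ satisfies $\Gamma'/N\cong\Lambda/(\Lambda\cap N)$, so $\rho$
is an irreducible representation of $\Gamma'/N$. For unit vectors $v,w$ and
$j\le J$, the Cauchy--Schwarz inequality and Corollary~\ref{cor:sieve} give
\begin{equation}\label{eq:short}
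\sum_{\gamma\in A_j}|\langle\rho(\gamma)v,w\rangle|
\le|A_j|^{\frac12}\Big(\sum_{\gamma\in\Gamma'\cap B_j}
|\langle\rho(\gamma)v,w\rangle|^2\Big)^{\frac12}
\le C|A_j|^{\frac12}(1+j)^{\frac12}e^{\frac{\tau j}2}\le Ce^{s_1j}.
\end{equation}
For $j>J$ we use only the bound $|A_j|\le Ce^{Dj}$.

Let $f$ be the vector provided by Lemma~\ref{lem:loc}. Choose a Borel set
$F\subseteq B_r$ which maps bijectively onto $\Lambda\bs\Lambda B_r$, and put
$u=f\one_F$. Then $f=P_\Lambda u$ and $\|u\|_2=1$, so that
$\|u\|_1^2\le\vol(B_r)$. Jensen's inequality for the spectral measure of $f$,
followed by \eqref{eq:unfold}, gives
\[
e^{-\theta t}\le\langle e^{-t\Delta}f,f\rangle
\le\vol(B_r)\sup_{x,y\in B_r}\ \sup_{|v|=|w|=1}\
\sum_{\gamma\in\Lambda}p_t(x^{-1}\gamma y)\,|\langle\rho(\gamma)v,w\rangle| .
\]
For $\gamma\in A_j$, the length $|x^{-1}\gamma y|$ differs from $j$ by at most
$2r+1$. On the shells with $j\le J$ we apply \eqref{eq:short}, and
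\eqref{eq:heat} with the parameter $s_2$. On the remaining shells we apply
\eqref{eq:heat} with the parameter $D+1$. This yields
\begin{align*}
e^{-\theta t}
&\le Ce^{-\lambda(s_2)t}\sum_{j\le J}(1+j)^De^{-(s_2-s_1)j}
+Ce^{(D+1)t}\sum_{j>J}(1+j)^De^{-j}\\
&\le C_1e^{-\lambda(s_2)t}+C_2e^{(D+1)t-J/2}.
\end{align*}
Since $\theta<\lambda(s_2)$, we can fix $t$ so that the first term is less than
$\frac12e^{-\theta t}$. We then fix $J$ so that the second term is also less
than $\frac12e^{-\theta t}$. This is a contradiction, and the theorem holds with
$m_0=e^{DJ}$.
\end{proof}

\subsection{Congruence covers}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $m_0$ from Theorem~\ref{thm:main}, and then $n_0$ from
Lemma~\ref{lem:small}. By \eqref{eq:decomp} and Theorem~\ref{thm:main} with
$N=\Gamma(n)$, the spectrum of $\Lambda(n)\bs\HH$ below $\lambda(s)$ comes from
irreducible representations of $\Lambda/\Lambda(n)$ of dimension less than
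$m_0$. These are representations of the quotient
$\Lambda/\Lambda(\gcd(n,n_0))$. Each of them occurs in \eqref{eq:decomp} with
the same multiplicity at both levels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(2)]
The preimage of the orientation preserving part of the Apollonian group under
the spin map is conjugate to a geometrically finite subgroup $\Lambda$ of
$SL_2(\Z[i])$ (see \cite{BK}). Its critical exponent is the Hausdorff dimension
of the gasket, and $1.30568<\delta<1.30569$ by \cite{VW}. Thus
$\delta>\frac{39}{32}$ and $\frac\delta2+\frac{39}{64}<1.2623$. We apply
Theorem~\ref{thm:intro} with $s=1.2623$, for which $s(2-s)>0.931$.
\end{proof}

\begin{rems*}
\begin{enumerate}
\item Theorem~\ref{thm:intro} includes the non-congruence subgroups of finite
index in $SL_2(\Z)$. For these it gives $s\le\frac{103}{128}+\epsilon$, which
would become $\frac34+\epsilon$ under Selberg's conjecture.
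\item For a rational quadratic form of signature $(D+1,1)$ with $D\ge2$, the
congruence subgroups have exponent $D-\frac12$ by \cite{BS}.
Theorem~\ref{thm:main} therefore applies to their geometrically finite subgroups
whenever $\delta>D-\frac12$.
\item The exponent $\frac{39}{32}$ in Theorem~\ref{thm:intro-sieve} cannot be
lowered below $1$, the value given by Selberg's conjecture. Indeed, the
$p$-dimensional constituent of the permutation representation on
$\mathbb P^1(\mathbb F_p)$ has a unit vector fixed by all upper triangular
matrices, and $\asymp T$ of these have norm at most $T$.
\end{enumerate}
\end{rems*}

\section{Combinatorial expansion}\label{sec:comb}

\subsection{The 1-2-3 graphs}

Let $a,b$ be as in \eqref{eq:ab}. They generate a free group, by the ping-pong
lemma. To obtain a numerical gap we work directly with weighted alternating
words in $a$ and $b$, using the weights
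\[
w_k=c\left(\tfrac23\right)^{|k|}\quad(k\ne0),\qquad c=\tfrac{13}{50}.
\]
For $\gamma=a^{k_1}b^{k_2}\cdots a^{k_{2\ell-1}}b^{k_{2\ell}}$ with all
$k_i\ne0$, put $w(\gamma)=\prod_iw_{k_i}$. Let $W_\ell$ be the set of these
elements.

\begin{lem}\label{lem:words}
$\sum_{\gamma\in W_\ell}w(\gamma)^2\|\gamma\|^{5/4}\le C(0.99)^{2\ell}$, with
$C$ independent of $\ell$.
\end{lem}

\begin{proof}
Given nonzero integers $j_1,j_2,\dots$, define $x_{-1}=0$, $x_0=1$ and
$x_i=3j_ix_{i-1}+x_{i-2}$. By induction $|x_{i-1}/x_i|\le\frac25$. For
$|y|\le\frac25$ and $k\ge1$, the concavity of $z\mapsto z^{5/8}$ gives
\[
(3k+y)^{5/4}+(3k-y)^{5/4}\le2(9k^2+y^2)^{5/8}\le2(9.16)^{5/8}k^{5/4}\le8k^{5/4},
\]
since $9.16^5<4^8$. With $z=\frac49$, H\"older's inequality now gives
\begin{align*}
\sum_{j\ne0}w_j^2|3j+y|^{5/4}
&\le8c^2\sum_{k\ge1}k^{5/4}z^k
\le8c^2\Big(\sum_{k\ge1}kz^k\Big)^{3/4}\Big(\sum_{k\ge1}k^2z^k\Big)^{1/4}\\
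&=8c^2\cdot\tfrac{36}{25}\left(\tfrac{13}5\right)^{1/4}<0.99 .
\end{align*}
As $x_i=x_{i-1}(3j_i+x_{i-2}/x_{i-1})$, summing over $j_i,j_{i-1},\dots,j_1$ in
this order shows that
\begin{equation}\label{eq:cont}
\sum_{j_1,\dots,j_i}w_{j_1}^2\cdots w_{j_i}^2\,|x_i|^{5/4}\le(0.99)^i .
\end{equation}
The first column of $\gamma\in W_\ell$ is $(x_{2\ell},x_{2\ell-1})$, for the
sequence $k_{2\ell},\dots,k_1$. Its second column is
$(x_{2\ell-1},x_{2\ell-2})$, for the sequence $k_{2\ell-1},\dots,k_1$. The lemma
follows from \eqref{eq:cont} and $\sum_jw_j^2<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(1)]
A nontrivial irreducible representation $\rho$ of $SL_2(\Z/n\Z)$ has dimension
at least $\frac{p-1}2$, where $p$ is the least prime factor of $n$. Indeed,
$u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ normally generates
the group, so $\rho(u)$ has an eigenvalue $\zeta\ne1$. As $u$ is conjugate to
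$u^{x^2}$ for every unit $x$, all the $\zeta^{x^2}$ are eigenvalues too.

If the claim fails, there are therefore irreducible congruence representations
$\rho_i$ of $\Gamma=SL_2(\Z)$ with $\dim\rho_i\to\infty$, and unit eigenvectors
$v_i$ of the adjacency operator with eigenvalue greater than $3.99$. Let $\pi$ be
a Hilbert space ultraproduct of the $\rho_i$, and $v$ the unit vector defined by
the $v_i$. Setting $Y_a=2-\pi(a)-\pi(a)^{-1}$ and $Y_b=2-\pi(b)-\pi(b)^{-1}$, we
have
\begin{equation}\label{eq:ybar}
\bar y:=\tfrac12\big(\langle Y_av,v\rangle+\langle Y_bv,v\rangle\big)
\le\tfrac1{200}.
\end{equation}

Letting $i\to\infty$ in Theorem~\ref{thm:intro-sieve} with $T$ fixed, we get
$\sum_{\|\gamma\|\le T}|\langle\pi(\gamma)x,y\rangle|^2\le CT^{39/32}\log T$ for
all unit vectors $x,y$. Since $\frac54>\frac{39}{32}$, dyadic summation gives
\begin{equation}\label{eq:weighted}
\sum_{\gamma\in\Gamma}\|\gamma\|^{-5/4}|\langle\pi(\gamma)x,y\rangle|^2\le C .
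\end{equation}
Consider the self-adjoint operators $A=\sum_{k\ne0}w_k\pi(a^k)$ and
$B=\sum_{k\ne0}w_k\pi(b^k)$. We have
$(AB)^\ell=\sum_{\gamma\in W_\ell}w(\gamma)\pi(\gamma)$. By Cauchy--Schwarz,
\eqref{eq:weighted} and Lemma~\ref{lem:words},
$\|(AB)^\ell\|\le C(0.99)^\ell$. Thus $AB$ has spectral radius less than one.

Summing the Poisson kernel
$\sum_{k\in\Z}(\frac23)^{|k|}e^{ik\phi}=\frac5{1+6(2-2\cos\phi)}$, we find
\[
1+A=g(Y_a),\quad1+B=g(Y_b),\qquad\text{where }g(y)=1-c+\frac{5c}{1+6y}.
\]
In particular $A,B\ge-c>-1$. For $0\le t\le1$ the operator
\[
H_t=(1+tA)^{-1}+(1+tB)^{-1}-1=(1+tA)^{-1}(1-t^2AB)(1+tB)^{-1}
\]
is self-adjoint by the first expression, and invertible by the second. It is
norm continuous in $t$ and $H_0=1$, so $H_1$ is positive definite. The function
$1/g$ is concave on $[0,\infty)$, and Jensen's inequality gives
\[
0<\langle H_1v,v\rangle\le\frac2{g(\bar y)}-1 .
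\]
Hence $g(\bar y)<2$, that is, $1+6\bar y>\frac{5c}{1+c}=\frac{65}{63}$. This
means that $\bar y>\frac1{189}$, contradicting \eqref{eq:ybar}.
\end{proof}

\subsection{Ramanujan complexes}

Let $F$ be a nonarchimedean local field with integers $\OO_F$, uniformizer
$\varpi$ and residue field $\mathbb F_q$. Let $G=PGL_d(F)$ and
$K=PGL_d(\OO_F)$. Assume that $\Gamma\le G$ acts simply transitively on the
vertices of the building $\mathcal B$, which are the homothety classes of
lattices in $F^d$. With $L_0=\OO_F^d$, let $\Sigma_\ell$ be the set of
$\gamma\in\Gamma$ for which $\gamma[L_0]=[L]$ with $L\subseteq L_0$ and $L_0/L$
cyclic of length $\ell$. Put $S=\Sigma_1$.

Let $N$ be a normal subgroup of finite index, $\bar\Gamma=\Gamma/N$ and
$X=N\bs\mathcal B$. We say that $X$ is a \emph{non-partite Ramanujan Cayley
complex} if every irreducible constituent of $L_0^2(N\bs G)$ with a $K$-fixed
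vector is tempered. Examples in which $\bar\Gamma$ is $PSL_d$ of an arbitrarily
large finite field are constructed in \cite{LPS,LSV}. The $K$-fixed matrix
coefficients of a tempered representation are bounded by the Harish-Chandra
function \cite{CHH}. The standard estimate for that function shows that the
Hecke operator of $\Sigma_\ell$ has norm at most
$C(1+\ell)^Cq^{\ell(d-1)/2}$ on $L^2_0(\bar\Gamma)$, with $C=C(q,d)$.

We apply Proposition~\ref{prop:sieve} to the discrete group $\Gamma$ itself, with
$\eta=\one_{\Sigma_\ell}$ and $\psi$ the indicator of the identity. For an
irreducible $\rho$ of $\bar\Gamma$ and any subset $W\subseteq\Sigma_\ell$,
Cauchy--Schwarz then gives
\begin{equation}\label{eq:subset}
\Big\|\sum_{\gamma\in W}\rho(\gamma)\Big\|^2
\le|W|\Big(\frac{|\Sigma_\ell|}{\dim\rho}+C(1+\ell)^Cq^{\ell(d-1)/2}\Big).
\end{equation}

The directed edges of type one in $X$ are the pairs
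$(g,s)\in\bar\Gamma\times S$. As in \cite{GP}, functions on them are the vectors
in $L^2(N\bs G)$ fixed by an edge stabilizer. Call $(s,t)\in S\times S$
\emph{straight} if $st\in\Sigma_2$. For a $0/1$ matrix $M$ supported on the
straight pairs, define
\[
(B_Mf)(g,s)=\sum_{t\in S}M(s,t)f(gs,t).
\]
If all straight pairs are allowed, $B_M$ is the geodesic edge flow, which for
$d=2$ is the non-backtracking operator. It is then an Iwahori--Hecke operator,
and its spectrum on Ramanujan complexes is bounded in \cite{LLP}. For other $M$
it is in general not a Hecke operator. The next statement is the precise form of
Theorem~\ref{thm:apps}(3).

\begin{thm}
Let $\alpha$ be the spectral radius of $M$, and $\epsilon>0$. There is an
$m_0=m_0(q,d,M,\epsilon)$ with the following property. If $X$ is a non-partite
Ramanujan Cayley complex, and all nontrivial irreducible representations of
$\bar\Gamma$ have dimension at least $m_0$, then the spectrum of $B_M$ consists
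of the spectrum of $M$ and of eigenvalues of modulus at most
$\sqrt{\alpha q^{(d-1)/2}}+\epsilon$.
\end{thm}

\begin{proof}
The operator $B_M$ is a direct sum of copies of the $S\times S$ block matrices
$B_\rho=(M(s,t)\rho(s))_{s,t}$, for $\rho\in\mathrm{Irr}(\bar\Gamma)$. The
trivial representation gives $M$. The $(s,t)$ block of $B_\rho^\ell$ is
$\sum\rho(s_1\cdots s_\ell)$, summed over the $M^\ell(s,t)$ sequences
$s=s_1,\dots,s_{\ell+1}=t$ allowed by $M$.

Such a sequence determines lattices $L_0\supset L_1\supset\dots\supset L_\ell$,
with $[L_i]=s_1\cdots s_i[L_0]$, in which each step has index $q$ and each
$L_{i-1}/L_{i+1}$ is cyclic. Multiplication by $\varpi$ thus maps $L_{i-1}/L_i$
isomorphically onto $L_i/L_{i+1}$. It follows that $L_0/L_\ell$ is cyclic and
that $L_i=\varpi^iL_0+L_\ell$. The products $s_1\cdots s_\ell$ are therefore
distinct elements of $\Sigma_\ell$.

If $\dim\rho\ge|\Sigma_\ell|$, then \eqref{eq:subset} gives
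\[
\|B_\rho^\ell\|\le|S|\,\|M^\ell\|^{1/2}
\big(1+C(1+\ell)^Cq^{\ell(d-1)/2}\big)^{1/2}.
\]
The $\ell$-th root of the right hand side tends to
$\sqrt{\alpha q^{(d-1)/2}}$. Fix $\ell$ for which it is within $\epsilon$ of
this limit, and take $m_0=|\Sigma_\ell|$.
\end{proof}

The full flow has growth rate $q^{d-1}$. The theorem shows that a spectral gap
survives the removal of transitions for as long as the growth rate stays above
the square root of this value. This is the analogue of the condition
$\delta>\tau$, with the Ramanujan property in place of Selberg's conjecture.

\begin{thebibliography}{CHH}
\small
\bibitem[BB]{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over
number fields}, Ann. of Math. 174 (2011).
\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for
Cayley graphs of $SL_2(\mathbb F_p)$}, Ann. of Math. 167 (2008).
\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Generalization of
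Selberg's $3/16$ theorem and affine sieve}, Acta Math. 207 (2011).
\bibitem[BK]{BK} J. Bourgain and A. Kontorovich, \emph{On the local-global
conjecture for integral Apollonian gaskets}, with an appendix by P. Varj\'u,
Invent. Math. 196 (2014).
\bibitem[BS]{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent.
Math. 106 (1991).
\bibitem[BV]{BV} J. Bourgain and P. Varj\'u, \emph{Expansion in
$SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. 188 (2012).
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix
coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[CM]{CM} I. Calder\'on and M. Magee, \emph{Explicit spectral gap for
Schottky subgroups of $SL(2,\Z)$}, arXiv preprint (2023).
\bibitem[DM]{DM} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on
hyperbolic space and Kleinian groups}, Proc. London Math. Soc. 57 (1988).
\bibitem[Ga]{Ga} A. Gamburd, \emph{On the spectral gap for infinite index
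``congruence'' subgroups of $SL_2(\Z)$}, Israel J. Math. 127 (2002).
\bibitem[GP]{GP} K. Golubev and O. Parzanchevski, \emph{Spectrum and
combinatorics of two-dimensional Ramanujan complexes}, arXiv:1406.6666.
\bibitem[Ko1]{Ko1} E. Kowalski, \emph{The large sieve and its applications},
Cambridge University Press, 2008.
\bibitem[Ko2]{Ko2} E. Kowalski, \emph{Explicit growth and expansion for $SL_2$},
Int. Math. Res. Not. (2013).
\bibitem[KS]{KS} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality
for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer.
Math. Soc. 16 (2003).
\bibitem[LLP]{LLP} E. Lubetzky, A. Lubotzky and O. Parzanchevski, \emph{Random
walks on Ramanujan complexes and digraphs}, J. Eur. Math. Soc. 22 (2020).
\bibitem[LP]{LP} P. Lax and R. Phillips, \emph{The asymptotic distribution of
lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal. 46 (1982).
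\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan
graphs}, Combinatorica 8 (1988).
\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels and U. Vishne, \emph{Explicit
constructions of Ramanujan complexes of type $\widetilde A_d$}, European J.
Combin. 26 (2005).
\bibitem[Lu]{Lu} A. Lubotzky, \emph{Cayley graphs: eigenvalues, expanders and
random walks}, Surveys in Combinatorics, 1995.
\bibitem[Ma]{Ma} M. Magee, \emph{Quantitative spectral gap for thin groups of
hyperbolic isometries}, J. Eur. Math. Soc. 17 (2015).
\bibitem[No]{No} M. Nori, \emph{On subgroups of $GL_n(\mathbb F_p)$}, Invent.
Math. 88 (1987).
\bibitem[Se]{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of
modular forms}, Proc. Sympos. Pure Math. 8 (1965).
\bibitem[Sh1]{Sh1} Y. Shalom, \emph{Expanding graphs and invariant means},
Combinatorica 17 (1997).
\bibitem[Sh2]{Sh2} Y. Shalom, \emph{Expander graphs and amenable quotients},
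Emerging Applications of Number Theory, IMA Vol. Math. Appl. 109 (1999).
\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of
automorphic representations}, Duke Math. J. 64 (1991).
\bibitem[VW]{VW} P. Vytnova and C. Wormell, \emph{Hausdorff dimension of the
Apollonian gasket}, Invent. Math. 239 (2025).
\bibitem[Wa]{Wa} P. S. Wang, \emph{On isolated points in the dual spaces of
locally compact groups}, Math. Ann. 218 (1975).
\bibitem[We]{We} B. Weisfeiler, \emph{Strong approximation for Zariski-dense
subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984).
\end{thebibliography}

\end{document}
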